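# Stationary points from noisy function values, and the optimality of gradient descent in fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many noisy function values are needed to find an ε-stationary point of a smooth nonconvex function on $\mathbb R^d$. For every $d\ge24$, up to absolute constants, the answer is
$$\frac{dL\Delta}{\epsilon^2}+\frac{d^2\sigma^2L^3\Delta}{\epsilon^6}.$$
With Lipschitz $p$-th derivatives, the complexity in each fixed dimension $d\ge 24$ is $\Theta(\epsilon^{-3-3/p})$. The lower bounds combine the weak-signal chain of Kwon, Kwon and Lyu with a new multiscale construction that fits an arbitrarily long chain into a fixed dimension. The same construction shows that gradient descent is optimal among randomized algorithms in dimension 8, and that stochastic gradient descent is optimal in dimension 16.

## 1. Problem and results

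For an integer $p\ge1$, consider the $C^p$ functions $f:\mathbb R^d\to\mathbb R$ such that $f(0)-\inf f\le\Delta$ and $D^pf$ is $L$-Lipschitz in operator norm. We study three oracles:

- $\mathsf V_\sigma$ returns $f(x)+\mathcal N(0,\sigma^2)$. This is the classical setting of Kiefer and Wolfowitz.
- $\mathsf G_\sigma$ returns $\nabla f(x)+\mathcal N(0,\sigma^2I/d)$.
- $\mathsf D$ returns $f(x)$ and all derivatives that exist at $x$, exactly.

Noise is independent across queries. Let $N(\mathsf O)$ be the least $N$ such that some randomized adaptive algorithm, using $N$ queries to $\mathsf O$, outputs $\hat x$ with $|\nabla f(\hat x)|\le\epsilon$ with probability at least $1/2$ for every such $f$. Queries and outputs are unrestricted.

### Previous results

**Function values.** Akhavan, Chzhen, Pontil and Tsybakov [2] proved the upper bound $O(d^2\epsilon^{-4-2/p})$. They also assume a Lipschitz gradient, and they allow more general noise. For $p=1$ their bound is $O(d^2\epsilon^{-6})$. Lower bounds for strongly convex functions [2, 3] give only order $d^2\epsilon^{-4}$.

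Xia and Yuan [4] recently proved $\Omega(d\epsilon^{-2})$ for exact values, and $\Omega(d\epsilon^{-4})$ in a different noise model with reusable samples. Both require $d\gtrsim\epsilon^{-2}\log(1/\epsilon)$. Zhang et al. [5] need only logarithmic dimension, but treat reusable samples and restrict queries to a ball.

**Derivatives.** Carmon et al. [6] proved $\Omega(\epsilon^{-1-1/p})$ for exact derivatives. Arjevani et al. [7] proved $\Omega(\epsilon^{-4})$ for stochastic gradients. Both need dimension polynomial in $1/\epsilon$.

With exact values and gradients, the complexity is logarithmic for $d=1$ [8]. For $d=2$ the deterministic complexity is $\Theta(1/\epsilon)$, by Hollender and Zampetakis [9], who pose fixed $d\ge3$ as an open problem. See [10] for recent low-dimensional results under higher smoothness. On the unit cube, gradient descent is suboptimal in every fixed dimension [11, 12].

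### New results

Put
$$\lambda=(\epsilon/L)^{1/p},\qquad K=\frac{\Delta}{\epsilon\lambda}=\Delta L^{1/p}\epsilon^{-1-1/p}.$$

**Theorem 1 (lower bounds).** There are $c_p,K_p>0$, depending only on $p$, such that for all $K\ge K_p$ and $\sigma\ge0$:

- (a) If $d\ge8$, then $N(\mathsf D)\ge c_pK$ and $N(\mathsf V_0)\ge c_p\,dK$.
- (b) If $d\ge16$, then $N(\mathsf G_\sigma)\ge c_pK(1+\sigma^2/\epsilon^2)$.
- (c) If $d\ge24$, then $N(\mathsf V_\sigma)\ge c_pK\big(d+d^2\sigma^2/(\epsilon\lambda)^2\big)$.

**Theorem 2 (upper bounds).** Let $K\ge1$ and $d\ge2$.

- (a) If $p=1$, then $N(\mathsf V_\sigma)\le CK\big(d+d^2\sigma^2/(\epsilon\lambda)^2\big)$.
- (b) For every $p$, $N(\mathsf V_\sigma)\le C_{p,d}K\big(1+\sigma^2/(\epsilon\lambda)^2\big)$ and $N(\mathsf D)\le C_pK$.

Theorem 1 is the main contribution. Theorem 2(a) is essentially known [2], as is the upper bound for $\mathsf D$ [13]. We include short proofs. The theorems have three consequences.

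1. **Noisy values with a Lipschitz gradient.** The formula in the abstract holds for all $d\ge24$, $\sigma\ge0$ and $\epsilon\le c\sqrt{L\Delta}$. It is tight in all five parameters, with no logarithmic loss.
2. **Higher smoothness.** For fixed $d\ge24$, $L$, $\Delta$ and $\sigma>0$, we have $N(\mathsf V_\sigma)=\Theta(\epsilon^{-3-3/p})$. So under independent noise, the exponent $4+2/p$ is suboptimal for every $p\ge2$.
3. **Fixed dimension.** We have $N(\mathsf D)=\Theta_p(K)$ for every $d\ge8$. This settles the unconstrained question of [9] in those dimensions. It also answers the question in [4] of whether dependence on $\Delta$ becomes linear above a dimension threshold, for the class with no Lipschitz bound on $f$ itself. For $p=1$ and $d\ge16$, the SGD bound $O(L\Delta\epsilon^{-2}+L\Delta\sigma^2\epsilon^{-4})$ of [14] is optimal.

### The idea

Kwon, Kwon and Lyu [1] prove an $\epsilon^{-6}$ lower bound for bilevel optimization by making the lower-level solution equal to the *value* of a hard chain. Each of the $\epsilon^{-2}$ links changes this scalar by only $O(\epsilon^2)$, and clipping stops distant queries from amplifying that signal. Each link therefore costs $\epsilon^{-4}$ samples.

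We use this mechanism for the value oracle. The proof in [1] relies on noise tailored to the instance and on a new orthogonal direction for each link. Neither is available here. Our links are instead short random moves of a compactly supported well, and a hierarchy of flat "rooms" prevents the algorithm from skipping them.

Several other ingredients have precedents: hidden paths [11, 12], a clock coordinate [15], hybrid arguments [16], and bounding mutual information through a log-Sobolev inequality [17]. Moving wells, and the reduction of exact values to linear measurements, also appear in [4].

Throughout, $c,C>0$ are absolute constants and $C_q$ depends only on $q$. None depends on the dimension. We do not optimize them, and some are very large.

## 2. The hard instance

Let $m=d-1\ge7$ and write $x=(t,z)\in\mathbb R\times\mathbb R^m$. We call the coordinate $t$ *time*. The algorithm may query times in any order. Let $\mathbb B(y,r)$ denote a closed ball in $\mathbb R^m$.

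**Wells.** Let $\theta=0$ on $(-\infty,0]$, $\theta=1$ on $[1,\infty)$, and $\theta(u)=(1+e^{1/u-1/(1-u)})^{-1}$ in between. This function is $C^\infty$ and satisfies $\theta'\ge\theta(1-\theta)$. Define
$$W_{y,r}(z)=\theta\big(2-2|z-y|/r\big).$$
It equals 1 on $\mathbb B(y,r/2)$, vanishes outside $\mathbb B(y,r)$, and satisfies
$$|\nabla W_{y,r}|\ge W_{y,r}(1-W_{y,r})/r.\tag{1}$$
A *well* with center $y$, radius $r$ and depth $h$ is the function $-hW_{y,r}$.

**Secrets.** A *secret* is an independent copy of $\xi=g/\sqrt{1+|g|^2}$, where $g\sim\mathcal N(0,I_m/m)$. The map $g\mapsto\xi$ is 1-Lipschitz, and $|\xi|<1$. Moreover,
$$\Pr\big(\xi\in\mathbb B(z,r)\big)\le(2r)^m\quad\text{for all }z,r.\tag{2}$$
Indeed, with $u=|g|^2$, the density of $\xi$ is
$$(m/2\pi)^{m/2}e^{-mu/2}(1+u)^{m/2+1}\le(m/2\pi)^{m/2}(2/\sqrt e)^m,$$
and the unit ball has volume at most $(2\pi e/m)^{m/2}$.

**Scales.** Set
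$$s_0=2^{64},\qquad s_{j+1}=s_j^{5/4},\qquad \rho_j=s_j^{1/2},\qquad R_j=s_j^{25/32}.$$
Let $n_0=0$, and $n_j=\lceil s_j/s_{j-1}\rceil$ for $j\ge1$. Then
$$\rho_{j+1}/R_j=s_j^{-5/32}\le2^{-10},\qquad R_{j-1}=\rho_{j+1}\quad(j\ge1).\tag{3}$$

**The schedule.** At each time there is one *active* well, with center $y(t)$, radius $r(t)$ and depth $h(t)$. There are also some wells of fixed center and radius, called *rooms*. The active depth grows at rate 2, in addition to the transfers described below.

Time is divided into phases $(t',t'']$. To *change* a quantity from $a$ to $b$ during a phase means to set it to
$$a+(b-a)\,\theta\big((t-t')/(t''-t')\big).$$

A *block* $B$ of level $j$ starts with active radius $\rho_{j+1}$. Let $y_B$ be the active center at its start. A *move of $B$* draws a fresh secret $\xi$ and changes the active center to $y_B+R_j\xi/4$. The block has six steps.

1. Change the active radius to $R_j$. At the end of this phase, at time $t_B$, split off a room with center $y_B$, radius $R_j$ and depth $h(t_B)-R_j$. The active well keeps depth $R_j$.
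2. Change the active radius to $\rho_j$.
3. Repeat $n_j$ times: make a move, then run a *child* block of level $j-1$.
4. Make one more move, the *exit move*.
5. Change the active radius to $\rho_{j+1}$.
6. Change the depth of the room to 0, adding what it loses to the active depth. Then delete the room.

Each move or radius change of $B$ lasts $R_j$. Step 6 lasts $s_j^{7/8}$. Blocks of level 0 are called *leaves*. Only the centers are random: all times, radii and depths are deterministic.

Given $T\ge s_0$, choose $J\ge1$ with $s_{J-1}\le T<s_J$. The *root* is a special block of level $J$ with $t_B=0$, $y_B=0$ and no room. It starts at time 0 with active radius $4R_J$ and depth $R_J$. It runs only steps 2–4, with $\lceil T/s_{J-1}\rceil$ children, and ends at time $t_*$.

Outside $[0,t_*]$, freeze the active center and radius, and set
$$h(t)=\begin{cases}R_J+2t\,\theta(t+1),&t\le0,\\ h(t_*)+2(t-t_*)\,\theta(1+t_*-t),&t\ge t_*.\end{cases}$$

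Let $\varphi(t)=-t+2t\,\theta(t+1)$, which equals $t$ for $t\ge0$. Let $\psi(z)=\int_0^{|z|}\theta(u/R_J-1)\,du$. Writing $a_B(t)$ for the depth of the room of $B$, define
$$F(t,z)=\varphi(t)+\psi(z)-\sum_{\text{rooms }B\text{ present at }t}a_B(t)W_{y_B,R_B}(z)-h(t)W_{y(t),r(t)}(z),$$
where $R_B$ is the room's radius. At phase endpoints, time derivatives of individual terms are taken from the left.

## 3. Geometry of the instance

**Lemma 3.**

(i) A non-root block of level $j$ lasts $\Theta(s_j)$ and contains $\Theta(s_j)$ leaves. Also $t_*\le CT$, and there are at least $cT$ leaves in total.

(ii) From step 3 to the end of a level-$j$ block $B$, the active ball and all rooms of proper descendants of $B$ lie in $\mathbb B(y_B,R_j/2)$.

(iii) A level-$j$ room has depth in $[0,Cs_{j+1}]$. On $(0,t_*]$ the active well satisfies $r\ge1$ and, for all $q\ge1$,
$$h\le Cr^2,\qquad 2\le h'\le Ch/r,\qquad |h^{(q+1)}|\le C_q,\qquad |y^{(q)}|+|r^{(q)}|\le C_qr^{1-q}.\tag{4}$$

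*Proof.* (i) The duration $\ell_j$ of a non-root block satisfies $\ell_j=n_j\ell_{j-1}+(n_j+4)R_j+s_j^{7/8}$. Since $s_j/s_{j-1}=s_j^{1/5}$,
$$\frac{\ell_{j-1}}{s_{j-1}}\le\frac{\ell_j}{s_j}\le(1+s_j^{-1/5})\frac{\ell_{j-1}}{s_{j-1}}+Cs_j^{-3/160}.$$
Every negative power of $s_j$ is summable over $j$, so $\ell_j=\Theta(s_j)$. Likewise the number of leaves is $n_1\cdots n_j=\Theta(s_j)$. The claims for the root follow because $R_J\le s_{J-1}\le T$.

(ii) Each move of $B$ ends within $R_j/4$ of $y_B$. By induction, a child's wells stay within $R_{j-1}\le R_j/8$ of such an endpoint. Moves follow segments. In $B$'s own phases from step 3 on, the active radius is at most $\rho_{j+1}\le R_j/8$. These three distances sum to at most $R_j/2$.

(iii) Splitting off and absorbing rooms conserve total depth. So during steps 2–5 of $B$, the depths of the active well and of the rooms of proper descendants sum to
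$$R_j+2(t-t_B)\in[R_j,Cs_j].\tag{5}$$
Applying (5) to the parent of $B$ gives the bound on the depth of $B$'s room. In $B$'s own phases we obtain:

| Phase | Active depth | Active radius |
|---|---|---|
| Step 1 | $R_j\le h\le Cs_{j+1}$ | $\rho_{j+1}\le r\le R_j$ |
| Steps 2–5 | $R_j\le h\le Cs_j$ | $\rho_j\le r\le4R_j$ |
| Step 6 | $cs_j\le h\le Cs_{j+1}$ | $r=\rho_{j+1}$ |

The lower bound in the last row uses (i) and (5). In every row $h\le Cr^2$.

In the first two rows, $h'=2\le Ch/r$. Also $y$ and $r$ change by at most $4R_j$ over a time $R_j\ge r/4$, which gives the last bound in (4).

In step 6, $y$ and $r$ are constant, and
$$2\le h'\le Cs_{j+1}s_j^{-7/8}=Cs_j/\rho_{j+1}\le Ch/r.$$
Finally, $|h^{(q+1)}|\le C_qs_{j+1}s_j^{-7/4}\le C_q$. ∎

**Lemma 4.** There is an absolute $c_0>0$ such that, for every value of the secrets:

(i) $F$ is $C^\infty$, and $\|D^qF\|\le C_q$ for all $q\ge2$.

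(ii) $F(0)-\inf F\le CT$.

(iii) If $|\nabla F(t,z)|<c_0$, then $t>t_*$ and $z\in\mathbb B(y(t_*),\rho_J)$.

*Proof.* (i) All derivatives of $\theta$ vanish at 0 and 1, so consecutive phases join smoothly. This includes splitting times. There the active profile agrees to infinite order with that of the new room, and their total depth is conserved.

Derivatives of $z\mapsto|z|$ have dimension-free bounds on $|z|\ge1/2$. Hence all derivatives of positive order of $W_{0,1}$ and $\psi$ are bounded. The same holds for $\varphi$.

Write $W(t,z)=W_{y(t),r(t)}(z)$. Rescale both variables by the current radius. By (4), the rescaled center and radius have bounded derivatives, so $\|D^qW\|\le C_qr^{-q}$. We also have $h\le Cr^2$ and $|h'|\le Cr$, and higher derivatives of $h$ are bounded. These bounds hold outside $[0,t_*]$ too. Leibniz's rule gives $\|D^q(hW)\|\le C_q$ for $q\ge2$.

Since $s_j^{7/8}\ge R_j$, a level-$j$ room satisfies
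$$\|D^q(a_BW_{y_B,R_j})\|\le C_qs_{j+1}R_j^{-q}.\tag{6}$$
At most one room of each level is present, and $\sum_js_{j+1}R_j^{-2}=\sum_js_j^{-5/16}<\infty$.

(ii) On $[0,t_*]$ the total depth is $R_J+2t$. With the formulas outside that interval, this gives $F\ge-R_J-t_*-2$ everywhere. Also $F(0)=-R_J$.

(iii) First let $t\le0$. If $|z|\le2R_J$, then $W=1$ and $\partial_tF=\varphi'-h'=-1$. Otherwise the radial derivative of $\psi$ is 1, and that of the well is nonnegative.

Next let $t>0$, with $z$ outside the active ball. The depth of an existing room never increases, so $\partial_tF\ge1$.

It remains to treat $0<t\le t_*$ with $z$ in the active ball. By Lemma 3(ii), each room is either concentric with the active well or has profile 1 on the active ball. A room in step 6 is of the second kind. Similarly, $\psi$ is either concentric with the active well or zero on its ball.

Thus every term of $\nabla_zF$ is a nonnegative multiple of $z-y(t)$. By (1) and (4),
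$$|\nabla_zF|\ge h|\nabla_zW|\ge c\,h'W(1-W).\tag{7}$$
Since $h'+\sum_Ba_B'=2$,
$$\partial_tF=-1+h'(1-W)-h\,\partial_tW.$$
The last term satisfies $|h\,\partial_tW|\le(|y'|+|r'|)\,h|\nabla_zW|\le C|\nabla_zF|$.

So if $|\nabla F|$ is below a small absolute constant, then $1/2\le h'(1-W)\le3/2$. Because $h'\ge2$, this forces $W\ge1/4$. Now (7) gives $|\nabla_zF|\ge c/8$. Hence $|\nabla F|$ is bounded below by an absolute constant in this region. ∎

## 4. Cutting the chain

Fix a leaf $i$. Let $I_i$ be the time interval of its only move, and let $\tau_i$ be the right endpoint. Let $\xi_i$ be the secret of that move and $g_i$ its underlying Gaussian. Call the other secrets *past* or *future* according to whether they are drawn before or after $\xi_i$.

At a time $t>\tau_i$, the *hidden wells* are the active well and all present rooms split off after $\tau_i$. Let $F_i$ be $F$ with the hidden wells deleted at all times $t>\tau_i$. We use $F_i$ only to define comparison oracles, with time derivatives taken from the left.

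The function $F_i$ does not depend on future secrets. It depends on $\xi_i$ only at times in $I_i$.

The *extended interval* of a non-root block is its own time interval together with the move that follows it. For the root it is $(0,\infty)$. Distinct blocks of the same level have disjoint extended intervals. For $t>\tau_i$, let $j(i,t)$ be the level of the lowest block that contains leaf $i$ and whose extended interval contains $t$. This block may be the leaf itself.

**Lemma 5.** Let $t>\tau_i$ and $j=j(i,t)$. The hidden wells at time $t$ are supported in a ball
$$H_i(t)=\mathbb B(\alpha\xi+b,\varrho),\qquad \varrho/\alpha\le8s_j^{-5/32}.$$
Here $\xi$ is either $\xi_i$ or a future secret, and it is a future secret if $j\ge1$. The choice of this secret and the numbers $\alpha,\varrho$ are deterministic, and $b$ depends only on the other secrets. Moreover, at time $t$,
$$|\nabla(F-F_i)|^2\le Cs_{j+1},\qquad |F-F_i|^2\le Cs_{j+1}^2.\tag{8}$$

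*Proof.* Let $B$ be the block that defines $j$. There are four cases.

1. *The time $t$ lies in a child $B'$ of $B$.* By minimality of $B$, this child comes after the one containing leaf $i$. The hidden wells lie in $\mathbb B(y_{B'},R_{j-1})$, and $y_{B'}=y_B+R_j\xi/4$ for a future secret $\xi$.

2. *The time $t$ lies in a move of $B$.* This move follows a child $B'$. By minimality, $B'$ comes after the child containing leaf $i$. The active center is a deterministic convex combination of
$$y_B+R_j\xi'/4+R_{j-1}\xi''/4\quad\text{and}\quad y_B+R_j\xi'''/4,$$
which involve three distinct future secrets. Either $\xi'$ or $\xi'''$ has coefficient at least $R_j/8$. The radius is $\rho_j$.

3. *The time $t$ lies in steps 5–6 of $B$, or $B$ is the root and $t>t_*$.* The active center is $y_B+R_j\xi/4$, where $\xi$ is the exit secret of $B$. The radius is at most $\rho_{j+1}$.

4. *The time $t$ lies in the move following $B$.* Let $A$ be the parent of $B$. The active center is a deterministic convex combination of $y_B+R_j\xi'/4$ and $y_A+R_{j+1}\xi''/4$. Here $\xi'$ is the exit secret of $B$ and $\xi''$ is a future secret. One of them has coefficient at least $R_j/8$. The radius is $\rho_{j+1}$.

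In cases 2–4, only the active well is hidden. The exit secret of $B$ is $\xi_i$ if $j=0$, and is a future secret otherwise. The bound on $\varrho/\alpha$ follows from (3).

By (5), the total hidden depth is at most $Cs_{j+1}$. The active well has gradient at most $|h'|+Ch/r\le C\sqrt h$. Hidden rooms have distinct levels $j'<j$, so by (6) their gradients sum to at most
$$C\sum_{j'<j}\rho_{j'+1}s_{j'}^{-5/32}\le C\rho_{j+1}.$$
This proves (8). ∎

Call a query $(t,z)$ a *hit* if $t>\tau_i$ and $z\in H_i(t)$. At any query that is not a hit, $F$ and $F_i$ have the same value and derivatives. Define the weight
$$w_i(t)=\begin{cases}1,&t\in I_i,\\ s_{j(i,t)}^{-35/32},&t>\tau_i,\\0,&\text{otherwise.}\end{cases}$$

Let $\nu\in\{0,1,2\}$ and $m\ge7+8\nu$. Fix the past secrets and a query with $t>\tau_i$, and put $j=j(i,t)$. By (2) and Lemma 5,
$$s_{j+1}^{\nu}\Pr(\text{hit})\le s_j^{5\nu/4}\big(16s_j^{-5/32}\big)^m\le C\,2^{-6m}w_i(t).\tag{9}$$
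For the last step, keep $7+8\nu$ of the $m$ factors and bound each remaining factor by $2^{-6}$. This is the source of the dimension thresholds 8, 16 and 24.

For given $t$ and $j$, all leaves with $j(i,t)=j$ lie in a single level-$j$ block. There are at most $Cs_j$ of them. Therefore
$$\sum_iw_i(t)\le1+C\sum_js_j^{-3/32}\le C\qquad\text{for every }t.\tag{10}$$

## 5. Proof of Theorem 1

Say that an output $(\hat t,\hat z)$ *succeeds* if $\hat z\in\mathbb B(y(t_*),\rho_J)$.

**Proposition 6.** There are absolute $c,\eta>0$ with the following property. In each row below, any algorithm making $N\le c\Lambda T$ queries to the random function $F$ succeeds with probability at most $0.3$.

| Oracle | Dimension | $\Lambda$ |
|---|---|---|
| $\mathsf D$ | $m\ge7$ | $\eta$ |
| $\mathsf V_0$ | $m\ge7$ | $\eta m$ |
| $\mathsf G_\sigma$, $\sigma>0$ | $m\ge15$ | $\eta m^2\sigma^2/d^2$ |
| $\mathsf V_\sigma$, $\sigma>0$ | $m\ge23$ | $\eta m^2\sigma^2$ |

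We prove this in Sections 5.1–5.4.

### 5.1 Reduction to one leaf

Write the queries as $x_l=(t_l,z_l)$. By (10) and Lemma 3(i), some leaf $i$ satisfies
$$\mathbb E\sum_lw_i(t_l)\le CN/T\le\Lambda/20,$$
provided $c$ is small. Fix this leaf.

Modify the algorithm as follows. If a query would take its total $w_i$-weight above $\Lambda$, it instead queries the origin for all remaining rounds and outputs the origin. By Markov's inequality, this lowers the success probability by at most $1/20$. Every possible run now satisfies
$$\sum_lw_i(t_l)\le\Lambda.\tag{11}$$
It suffices to show that the modified algorithm succeeds with probability at most $1/4$.

Condition on its random seed and on the past secrets. The *cut run* is its run with answers generated from $F_i$. Hits and success in that run are still defined by the true secrets.

The point $y(t_*)$ is $R_J/4$ times a future secret. By (2), any output independent of the future secrets succeeds with probability at most
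$$(8\rho_J/R_J)^m\le2^{-6m}.\tag{12}$$

### 5.2 Exact derivatives

Take $\eta<1$. By (11), no query has time in $I_i$, so the cut run is deterministic. By (9) with $\nu=0$, it contains a hit with probability at most $C\eta$. If it contains no hit, it coincides with the true run. The success probability is therefore at most $C\eta+2^{-6m}\le1/4$ for small $\eta$.

### 5.3 Exact values

By Section 5.2, after decreasing $\eta$, we may assume that $m$ exceeds any given absolute constant. By (11), at most $\lfloor m/2\rfloor$ queries have time in $I_i$. The answer to such a query depends on $\xi_i$ only through $|\xi_i|$ and $\langle z-y_B,\xi_i\rangle$, where $B$ is the leaf.

Apply Gram–Schmidt to these vectors $z-y_B$, and pad with further directions if needed. The cut run is then determined by $|\xi_i|$ and the coordinates of $\xi_i$ along $\lfloor m/2\rfloor$ adaptively chosen orthonormal directions.

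By rotation invariance and induction on the number of directions, given these data the remaining component of $\xi_i$ is uniform on a sphere in a subspace of dimension $k=\lceil m/2\rceil$. The same induction shows that the radius $S$ of this sphere has the same law as for fixed coordinate directions:
$$S^2\overset{\rm law}{=}\frac{g_{(1)}^2+\dots+g_{(k)}^2}{1+|g|^2},\qquad g\sim\mathcal N(0,I_m/m).$$
This tends to $1/4$ in probability as $m\to\infty$. So we may assume $\Pr(S<1/4)\le0.1$.

Condition on data with $S\ge1/4$, and consider a query of the cut run with $t>\tau_i$. If the secret in Lemma 5 is a future secret, (9) still applies.

Otherwise $j(i,t)=0$. Given the other secrets, a hit confines $\xi_i$ to a ball of radius at most $2^{-7}\le S/2$. It therefore confines the direction $u$ of the remaining component to a cap $\langle u,u_0\rangle\ge1/2$, for some unit vector $u_0$. By Chebyshev's inequality, this cap has probability at most $4/k$.

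When $j(i,t)=0$, the weight $w_i(t)$ is an absolute constant. So in both cases the hit probability is at most $Cw_i(t)/m$. By (11) and (12), the true run succeeds with probability at most $0.1+C\eta+2^{-6m}\le1/4$.

### 5.4 Gaussian noise

We treat both noisy oracles together. Answers lie in $\mathbb R^k$ and have noise $\mathcal N(0,vI_k)$, where
$$(k,v,\nu)=(d,\sigma^2/d,1)\ \text{ for }\mathsf G_\sigma,\qquad (k,v,\nu)=(1,\sigma^2,2)\ \text{ for }\mathsf V_\sigma.$$
In both cases $\Lambda=\eta m^2v/k$ and $m\ge7+8\nu$.

Let $\mu(x)$ and $\mu_i(x)$ be the mean answers for $F$ and $F_i$. Let $Y=(Y_1,\dots,Y_N)$ be the sequence of answers, which determines the queries and the output. Consider three joint laws of $Y$ and the non-past secrets:

- $P$, the law of the true run;
- $P_1$, the law of the cut run;
- $P_0$, the product of the two marginals of $P_1$.

Define
$$\mathcal E=\frac1v\sum_l|\mu(x_l)-\mu_i(x_l)|^2,\qquad \mathcal A=\{\mathcal E>1/100\}\cup\{\text{success}\}.$$

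**Step 1: $\mathcal A$ is exponentially unlikely under $P_0$.** Under $P_0$ the queries are independent of the secrets. By (8), (9) and (11),
$$\mathbb E_{P_0}\mathcal E\le C2^{-6m}\Lambda/v\le C\eta m^22^{-6m}.$$
For small $\eta$, Markov's inequality and (12) give
$$P_0(\mathcal A)\le(1+m^2)2^{-6m}\le2^{-m}.$$

**Step 2: the cut run learns little.** Let $\pi_g$ be the density of $Y$ in the cut run given $g_i=g$. Future secrets are independent of $(g_i,Y)$, so
$$\mathrm{KL}(P_1\|P_0)=I(g_i;Y)=\int\mathrm{Ent}_g\big(\pi_g(\omega)\big)\,d\omega,$$
where $\mathrm{Ent}(\phi)=\mathbb E\phi\log\phi-\mathbb E\phi\log\mathbb E\phi$.

Gross's log-Sobolev inequality [18] for $\mathcal N(0,I_m/m)$ states that $\mathrm{Ent}(\phi)\le\frac1{2m}\mathbb E[|\nabla\phi|^2/\phi]$ for smooth positive $\phi$. Therefore
$$I(g_i;Y)\le\frac1{2m}\,\mathbb E_{P_1}|\nabla_g\log\pi_{g_i}(Y)|^2.$$
The score is
$$\nabla_g\log\pi_g(Y)=\frac1v\sum_l\big(D_g\mu_i(x_l)\big)^{\!\top}\big(Y_l-\mu_i(x_l)\big).$$
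Given $g$, its summands are martingale differences. Its second moment is thus $v^{-1}\mathbb E\sum_l\|D_g\mu_i(x_l)\|_{\rm HS}^2$.

The Jacobian $D_g\mu_i(x_l)$ vanishes unless $t_l\in I_i$. On $I_i$, the only term depending on $g$ is the active well of a leaf, whose depth, radius, displacement and duration are on an absolute scale. So the Jacobian has operator norm at most $C$, and its rank is at most $k$. By (11), at most $\Lambda$ queries have time in $I_i$. Hence
$$\mathrm{KL}(P_1\|P_0)\le\frac{Ck\Lambda}{mv}=C\eta m.$$

Data processing for the indicator of $\mathcal A$ gives
$$P_1(\mathcal A)\log\frac1{P_0(\mathcal A)}\le\mathrm{KL}(P_1\|P_0)+\log2.$$
Since $m\ge15$, we obtain $P_1(\mathcal A)\le C\eta+1/m\le0.1$ for small $\eta$.

**Step 3: return to the true run.** Fix all secrets. Stop a run just before any query that would take the partial sum defining $\mathcal E$ above $1/100$. The stopped run determines whether $\mathcal A$ occurs.

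A query $x$ contributes $|\mu(x)-\mu_i(x)|^2/(2v)$ to the KL divergence between the cut and true runs. By the chain rule, the divergence between the two stopped runs is at most $1/200$. By Pinsker's inequality, their total variation distance is at most $1/20$.

Averaging over the secrets gives
$$P(\text{success})\le P(\mathcal A)\le P_1(\mathcal A)+1/20<1/4.$$
This proves Proposition 6. ∎

### 5.5 Rescaling

Take $c_0$ and $C_{p+1}$ from Lemma 4, and set
$$\lambda'=(2C_{p+1}/c_0)^{1/p}\lambda,\qquad f(x)=\frac{2\epsilon\lambda'}{c_0}F(x/\lambda').$$
Then $\|D^{p+1}f\|\le L$. Choose $T=c_p'K$ with $c_p'$ small enough that $f(0)-\inf f\le\Delta$. The assumption $K\ge K_p$ ensures $T\ge s_0$.

If $|\nabla f(x)|\le\epsilon$, then $|\nabla F(x/\lambda')|<c_0$, so $x/\lambda'$ succeeds by Lemma 4(iii). Noise level $\sigma$ for $f$ corresponds to noise level $c_0\sigma/(2\epsilon)$ for gradients of $F$, and $c_0\sigma/(2\epsilon\lambda')$ for values of $F$.

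Proposition 6 bounds the average success probability over the secrets. So for each algorithm within its budget, some fixed instance has success probability below $1/2$. The four rows give lower bounds of orders
$$K,\qquad dK,\qquad K\sigma^2/\epsilon^2,\qquad Kd^2\sigma^2/(\epsilon\lambda)^2.$$
An exact oracle can simulate its noisy version. Hence the first bound also holds for $\mathsf G_\sigma$, and the second for $\mathsf V_\sigma$. Theorem 1 follows. ∎

The hard function has $\|D^2f\|=O_p(L^{1/p}\epsilon^{1-1/p})$. So for $p\ge2$ and small $\epsilon$, the lower bounds persist if a fixed Lipschitz constant for the gradient is also imposed, as in [2].

## 6. Proof of Theorem 2

Both algorithms start at the origin.

**(a)** Put $r=\epsilon/(6L)$. At the current point $x$, draw $u$ uniformly from the unit sphere and obtain noisy values $Y_\pm$ at $x\pm ru$. Set
$$G=\frac d{2r}(Y_+-Y_-)u,\qquad x^+=x-\gamma G.$$
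By the divergence theorem, $\mathbb EG$ is the average of $\nabla f$ over the ball of radius $r$ about $x$. Thus $|\mathbb EG-\nabla f(x)|\le Lr$.

The function $u\mapsto f(x+ru)-f(x-ru)$ is odd, and its gradient has norm at most $2r(|\nabla f(x)|+Lr)$. The Poincaré inequality on the sphere, $\mathrm{Var}(\phi)\le\mathbb E|\nabla\phi|^2/(d-1)$, gives
$$\mathbb E|G|^2\le4d\big(|\nabla f(x)|^2+L^2r^2\big)+\frac{d^2\sigma^2}{2r^2}.$$
For $\gamma\le1/(8dL)$, smoothness therefore yields
$$\mathbb Ef(x^+)\le f(x)-\frac\gamma4|\nabla f(x)|^2+\frac{3\gamma}4L^2r^2+\frac{L\gamma^2d^2\sigma^2}{4r^2}.$$
Choose
$$\gamma=\min\Big\{\frac1{8dL},\frac{\epsilon^2r^2}{6Ld^2\sigma^2}\Big\},\qquad M=\Big\lceil\frac{24\Delta}{\gamma\epsilon^2}\Big\rceil.$$
Output a uniformly random point $\hat x$ among the first $M$ iterates. Telescoping gives
$$\mathbb E|\nabla f(\hat x)|^2\le\epsilon^2\big(\tfrac16+\tfrac1{12}+\tfrac16\big)<\epsilon^2/2.$$
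By Markov's inequality the algorithm succeeds with probability at least $1/2$. It uses $2M$ queries, which is the claimed order.

**(b)** We use an interpolation version of the regularized Taylor method of [13]. Fix $\binom{d+p}{p}$ nodes in the unit ball at which interpolation by polynomials of degree at most $p$ is uniquely solvable. Let $r=\kappa\lambda$ and $a=\epsilon r/4$, with $\kappa$ chosen below.

At the current point $x$, let $\phi(u)=f(x+ru)$. Average $n$ noisy values of $\phi$ at each node, and let $Q$ be the interpolating polynomial. Put
$$\zeta=\sup_{|u|\le1}\big(|Q(u)-\phi(u)|+|\nabla Q(u)-\nabla\phi(u)|\big).$$
On the unit ball, the degree-$p$ Taylor polynomial of $\phi$ approximates its value and gradient within $Lr^{p+1}=\kappa^p\epsilon r$. Interpolation is a fixed linear map that reproduces this polynomial. Hence, conditionally on $x$,
$$\mathbb E\zeta\le C_{p,d}\big(\kappa^p\epsilon r+\sigma/\sqrt n\big).$$
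Choose $\kappa=\kappa(p,d)$ small and $n=O_{p,d}(1+\sigma^2/(\epsilon\lambda)^2)$ so that $\mathbb E\zeta\le a/10$.

Let $u^+$ minimize $Q(u)+a|u|^2$ over the unit ball, which requires no queries. Set $x^+=x+ru^+$. Comparing with $u=0$ gives
$$a|u^+|^2\le f(x)-f(x^+)+2\zeta.\tag{13}$$
If $|u^+|<1$ and $\zeta\le2a$, then $\nabla Q(u^+)=-2au^+$, and so
$$|\nabla f(x^+)|\le(2a+\zeta)/r\le\epsilon.$$

Run $M=\lceil4\Delta/a\rceil=O_{p,d}(K)$ steps, and output $x^+$ from a uniformly random step. Summing (13) shows that $|u^+|=1$ at that step with probability at most $1/4+1/5$. Also $\Pr(\zeta>2a)\le1/20$. The failure probability is therefore at most $1/2$.

With the oracle $\mathsf D$, take $Q$ to be the Taylor polynomial itself. Each step then costs one query, and $\kappa$ depends only on $p$. ∎

## 7. What remains open

We do not claim that the thresholds 8, 16 and 24 are the smallest possible. In particular, our results leave exact derivatives open for $3\le d\le7$. For noisy values with $p\ge2$, they determine the dependence on $\epsilon$, $\sigma$, $L$ and $\Delta$, but not whether the factor $d^2$ in the lower bound can be attained.
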